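\documentclass[a4paper]{article}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{dfn}{Definition}[section]
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{thm}[dfn]{Theorem}

\newcommand{\HH}{\mathbf H}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Int}{\operatorname{int}}

\begin{document}

\title{Essential hypersurfaces of hyperbolic 4-manifolds\\
that lift to no finite cover}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Every closed orientable hyperbolic four-manifold tiled by right-angled 120-cells is shown to receive a $\pi_1$-injective map from a closed hyperbolic three-manifold that lifts to no nontrivial finite cover. Unlike essential surfaces in hyperbolic three-manifolds, this hypersurface is not virtually embedded.
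\end{abstract}

\tableofcontents

\section{Introduction}

Let $\cT$ be the tiling of $\HH^4$ by right-angled 120-cells. Throughout, $G$ is a torsion-free, orientation preserving subgroup of finite index in its symmetry group $\Aut(\cT)$, and $M=\HH^4/G$. These closed hyperbolic four-manifolds exist by Selberg's lemma, they are arithmetic, and every finite cover of one of them is of the same kind.

An \emph{essential hypersurface} in a closed hyperbolic $n$-manifold is a $\pi_1$-injective map $f$ from a closed aspherical $(n-1)$-manifold. We call $f$ \emph{virtually embedded} if some lift of $f$, from a finite cover of the source to a finite cover of the target, is homotopic to an embedding. All covers are connected.

\vskip\baselineskip
Whether essential hypersurfaces lift to embeddings is a classical problem, see the survey \cite{Matsumoto}. For hyperbolic manifolds the answer is positive when $n=2$, by Scott \cite{Scott}, and when $n=3$, by Agol's theorem that finitely generated subgroups are separable \cite{AgolHaken}. In every dimension it is positive for totally geodesic hypersurfaces \cite{LongImmersions}. Moreover, in arithmetic lattices of simplest type, such as $G$, all geometrically finite subgroups are separable \cite{ALR,BHW}. Essential hypersurfaces that are not totally geodesic can be obtained by cutting and pasting geodesic ones, as in \cite{HanJiang}.

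Outside hyperbolic geometry, Rubinstein and Wang found essential surfaces in graph manifolds that are not virtually embedded \cite{RubinsteinWang}. Sun showed that a mixed three-manifold has a finite cover with an essential surface that lifts to no further cover \cite[Remark~3.9]{SunDuke}. He also proved that closed arithmetic hyperbolic four-manifold groups have finitely generated subgroups that are not separable \cite{SunAmalgams}. The subgroups built there are amalgamated along infinitely generated groups, and are in general not finitely presented.

As far as we know, the lifting problem was open for hyperbolic manifolds of every dimension $n\geq4$. We answer it negatively in dimension four.

\begin{thm}\label{thm:main}
There are a closed orientable hyperbolic three-manifold $N$ and a $\pi_1$-injective map $f\colon N\to M$ that does not lift to any finite cover of $M$ of degree greater than one.
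\end{thm}

\begin{thm}\label{thm:notembedded}
The map $f$ of Theorem~\ref{thm:main} can be chosen so that it is not virtually embedded.
\end{thm}

If $M$ is spin, which always holds in a finite cover \cite{Sullivan}, then $TN$ and $f^*TM$ are trivial. In that case $f$ is homotopic to an immersion, by Hirsch's theorem \cite{Hirsch}.

A subgroup of $G$ is \emph{dense} if it is dense in the profinite topology, that is, if no proper subgroup of finite index contains it. Theorem~\ref{thm:main} says that $f_*\pi_1(N)$ is dense. In particular $G$ fails the engulfing property of Long \cite{LongEngulfing}.

\begin{cor}\label{cor:groups}
The group $G$ has a finitely presented dense subgroup of infinite index. It also has a closed surface subgroup that is not separable.
\end{cor}

For a discrete group $H$ of isometries of $\HH^4$, we write $\Lambda(H)\subset S^3$ for its limit set and $\Omega(H)$ for its domain of discontinuity. The next notion links the two halves of the argument.

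\begin{dfn}\label{dfn:border}
A subgroup $H<G$ is \emph{bordered} if there are
\begin{itemize}
\item[--] a compact orientable aspherical three-manifold $V$ with $\pi_1(V)=H$, and
\item[--] a nonempty closed orientable smooth surface $S\subset\Omega(H)/H$, possibly disconnected, with no spherical component,
\end{itemize}
such that the boundary of the universal cover $\widetilde V$ is $H$-equivariantly homeomorphic to the preimage $\widetilde S\subset\Omega(H)$ of $S$.
\end{dfn}

Theorem~\ref{thm:main} is the combination of the two statements below.

\begin{thm}\label{thm:reflection}
Every bordered subgroup of $G$ is contained in a subgroup of $G$ that is isomorphic to the fundamental group of a closed orientable hyperbolic three-manifold and has nonempty domain of discontinuity.
\end{thm}

\begin{thm}\label{thm:dense}
The group $G$ has a dense bordered subgroup.
\end{thm}

To prove Theorem~\ref{thm:reflection}, we cover $\widetilde S$ by small round balls bounded by walls of $\cT$, in such a way that the nerve of the covering triangulates $\widetilde S$. The reflections in these balls then realize Davis's reflection trick \cite{Davis} for $V$ inside $\Aut(\cT)$. No geometric finiteness of $H$ is needed. Kleinian groups built from balls that cover a knot or a surface appear in work of Gromov, Lawson and Thurston \cite{GLT} and of Apanasov and Tetenov \cite{ApanasovTetenov}. Enlarging a subgroup by reflections in the walls of a right-angled tiling is an idea of Scott \cite{Scott}, applied to $\cT$ in \cite{ALR}. Our task is to control the topology of the nerve, although the balls cannot be moved.

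For Theorem~\ref{thm:dense}, we first find two closed three-manifold groups in $G$ that share a loxodromic element. The subgroup $H$ is a free product of three of their virtual fibers and a free group. The fibrations advance at incompatible rates along the common axes, and a parity argument forces every finite index subgroup containing $H$ to contain a fourth fiber. This is a variant of Sun's mechanism for non-separability in cyclic amalgams \cite{SunDuke}. Fiber subgroups were used earlier in dimension four by Kapovich and Potyagailo \cite{KP} and by Bowditch and Mess \cite{BowditchMess}. The free factor of $H$ is chosen so that, with the fourth fiber, it generates a group containing a generating set of $G$. The surface $S$ is assembled from the three fibers.

Right-angled tilings are essential to the method, and we make no claim about other commensurability classes or higher dimensions.

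Section~\ref{sec:pearls} contains the proof of Theorem~\ref{thm:reflection}. The two three-manifold groups and their fibers are set up in Section~\ref{sec:blocks}. In Section~\ref{sec:dense} we prove Theorem~\ref{thm:dense} and deduce the remaining statements.

\section{Covering a surface by orthogonal balls}
\label{sec:pearls}

In this section $H$ is an infinite subgroup of $G$ with $\Omega(H)\neq\emptyset$. It acts freely and properly on $\Omega(H)$, where we fix a complete $H$-invariant Riemannian metric. Theorem~\ref{thm:reflection} is proved in three steps.
\begin{itemize}
\item[--] \emph{Step 1.} A surface in $\Omega(H)/H$ is approximated by a piecewise spherical one.
\item[--] \emph{Step 2.} The latter is covered by much smaller balls, whose nerve is a surface.
\item[--] \emph{Step 3.} We reflect in the small balls.
\end{itemize}

\subsection{Pearls}

A \emph{wall} is a hyperplane of $\HH^4$ that contains a facet of $\cT$. The reflection in a wall belongs to $\Aut(\cT)$. This cocompact lattice contains no parabolic element and no copy of $\Z^2$. Hence two distinct walls are orthogonal or have disjoint closures in $\HH^4\cup S^3$.

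A \emph{pearl} is a closed round ball in $S^3$ bounded by the sphere at infinity of a wall. Two distinct pearls contained in $\Omega(H)$ cannot cover $S^3$, so they are disjoint, nested, or orthogonal.

\begin{dfn}
A family of pearls contained in $\Omega(H)$ is \emph{admissible} if it is a finite union of $H$-orbits and any two of its members are disjoint or orthogonal. A \emph{clique} is a nonempty set of pairwise orthogonal members.
\end{dfn}

We recall the standard facts on the reflection group of an admissible family $\cF$, see \cite[Ch.~6]{Davis}. The family is locally finite in $\Omega(H)$. In a suitable ball model the pearls of a clique are coordinate hemispheres. Thus a clique has at most four elements, and the cliques are the simplices of the nerve of $\cF$.

Removing from $\HH^4$ the open half-spaces spanned by the pearls leaves a right-angled polyhedron $P(\cF)$. Its interior is nonempty, as it contains every geodesic with endpoints in $\Lambda(H)$. Its proper faces $F_T$ are indexed by the cliques $T$.

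The reflections in the members of $\cF$ generate the right-angled Coxeter group $R$ associated to the nerve, and $P(\cF)$ is a strict fundamental domain for $R$. Since $H$ preserves $P(\cF)$, it generates with $R$ a semidirect product $R\rtimes H<\Aut(\cT)$. Similarly, the complement in $\Omega(H)$ of the interiors of the pearls is a strict fundamental domain for $R$ on an open subset of $\Omega(R\rtimes H)$.

\begin{lem}\label{lem:cover}
Let $K\subset\Omega(H)$ be closed and $H$-invariant, with $K/H$ compact. There is $\kappa\geq1$ with the following property. For every small $\varepsilon>0$ there is an admissible family of pearls with diameters in $[\varepsilon,\kappa\varepsilon]$, whose interiors cover $K$ and all meet $K$.
\end{lem}

\begin{proof}
The tiles are compact, so every geodesic ray crosses some wall transversally. By cocompactness, there are $l,\vartheta>0$ such that every geodesic segment of length $l$ crosses a wall at an angle at least $\vartheta$.

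Use the upper half-space model with $\infty\in\Lambda(H)$. Apply the above to the vertical segment over $p\in\R^3$ between the heights $h$ and $e^lh$. It yields a pearl that contains $p$ in its interior and has Euclidean radius between $h$ and $e^lh/\sin\vartheta$.

Write $K=HK_0$ with $K_0$ compact. Near $K_0$ the invariant metric and the Euclidean metric are comparable. Hence, for a suitable $\kappa$ and all small $\varepsilon$, the pearls in $\Omega(H)$ with diameter in $[\varepsilon,\kappa\varepsilon]$ and with interior meeting $K$ cover $K$ by their interiors. Only finitely many of them meet $K_0$, because the corresponding walls meet a fixed compact subset of $\HH^4$. Those that are maximal for inclusion form the required family.
\end{proof}

\subsection{A piecewise spherical surface}

Let $S\subset\Omega(H)/H$ be a closed connected orientable smooth surface of positive genus, with a collar $Z=S\times[-2,2]$. Tildes denote preimages in $\Omega(H)$, and $\tau\colon\widetilde Z\to[-2,2]$ is the second coordinate.

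\begin{lem}\label{lem:spherical}
There is an admissible family $\cB$ such that, if $U$ is the union of the interiors of its members, then
$$
\widetilde S'=\partial U\cap\{|\tau|\leq 1/2\}
$$
is contained in $\{|\tau|\leq1/4\}$. Its quotient $S'$ is a surface that separates the two components of $\partial Z$, and the inclusion $S'\subset Z$ is a homotopy equivalence.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:cover} to $K=\{|\tau|\leq1\}$ with $\varepsilon$ small. For a pearl $B$ of the resulting family put
$$
\mu(B)=\tfrac12\big(\max_B\tau+\min_B\tau\big),
$$
and let $\cB$ consist of the pearls with $\mu(B)\leq0$. For small $\varepsilon$, the set $U$ contains $\{-1\leq\tau\leq-1/4\}$ and its closure lies in $\{\tau<1/4\}$.

Let $p\in\widetilde S'$, and let $B_1,\dots,B_k$ be the members of $\cB$ that contain $p$. They all have $p$ on their boundary, so $1\leq k\leq3$. We claim that some tangent vector at $p$ points strictly into every $B_i$ and strictly decreases $\tau$.

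We may assume that $p$ lies in a fixed compact set. Take Euclidean coordinates centered at $p$, and choose a pearl $B_0$ of the original family with $p$ in its interior. Since $p\notin U$,
\begin{equation}\label{eqn:mu}
\mu(B_i)\leq0<\mu(B_0)\qquad(1\leq i\leq k).
\end{equation}
Let $o_i$ and $r_i$ be the Euclidean center and radius of $B_i$. The radii are comparable to $\varepsilon$. The pearls $B_0,\dots,B_k$ are pairwise orthogonal, and $|o_i|=r_i$ for $i\geq1$. Therefore, for distinct $i,j\geq1$,
$$
\langle o_i,o_j\rangle=0,\qquad 2\langle o_0,o_i\rangle=|o_0|^2-r_0^2<0.
$$
By Taylor's formula, $\mu(B_i)=\tau(p)+d\tau_p(o_i)+O(\varepsilon^2)$ for $0\le i\le k$, uniformly in $p$.

Suppose that $\nabla\tau(p)$ is a nonnegative combination of $o_1,\dots,o_k$. Then $d\tau_p(o_0)\leq0$, while $d\tau_p(o_i)\geq r_i|\nabla\tau(p)|/\sqrt3$ for some $i\geq1$. For small $\varepsilon$ this gives $\mu(B_i)>\mu(B_0)$, contrary to \eqref{eqn:mu}. So $\nabla\tau(p)$ lies outside the closed convex cone spanned by $o_1,\dots,o_k$. Hence there is a vector $\zeta$ with $d\tau_p(\zeta)<0$ and $\langle\zeta,o_i\rangle\geq0$ for $i\geq1$. Adding a small positive multiple of $o_1+\dots+o_k$ proves the claim.

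The conditions in the claim are open and convex. A partition of unity thus gives an $H$-invariant vector field $\zeta$ on $\{|\tau|\leq1/2\}$ with $d\tau(\zeta)=-1$, which at each point of $\widetilde S'$ points strictly into all members of $\cB$ through that point. Every flow line starts outside $\overline U$ and ends in $U$. Whenever it meets $\widetilde S'$, it passes from the exterior of $U$ into $U$. So it meets $\widetilde S'$ exactly once, and the flow projects the compact set $S'$ homeomorphically onto $S\times\{-1/2\}$.
\end{proof}

\subsection{The nerve of a finer covering}

Using Lemma~\ref{lem:cover} again, cover $\widetilde S'$ by the interiors of an admissible family $\cC$, each of which meets $\widetilde S'$. We take its pearls so small that:
\begin{itemize}
\item[--] they lie in $\{|\tau|<1/2\}$;
\item[--] their diameters are less than the diameter of any member of $\cB$, and less than half the distance between any two disjoint members of $\cB$.
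\end{itemize}

\begin{lem}\label{lem:nerve}
The nerve $L$ of $\cC$ is a triangulated surface without boundary.
\end{lem}

\begin{proof}
A pearl $C\in\cC$ is too small to contain a member of $\cB$. It is not contained in one either, since its interior meets $\partial U$. Thus $\cB\cup\cC$ is admissible. Let $\sigma(C)$ be the set of members of $\cB$ that meet $C$. It is nonempty. If $C,C'\in\cC$ meet, then $\sigma(C)\cup\sigma(C')$ is a clique, by the choice of diameters.

In that case one of $\sigma(C)$ and $\sigma(C')$ contains the other. Otherwise, pick $B\in\sigma(C)\setminus\sigma(C')$ and $B'\in\sigma(C')\setminus\sigma(C)$. The reflections in $B,C'$ and those in $B',C$ generate two commuting infinite dihedral groups, and so a copy of $\Z^2$, which is impossible.

Consequently, for each clique $T\subset\cC$, the set $\sigma(T)=\bigcap_{C\in T}\sigma(C)$ is nonempty and $T\cup\sigma(T)$ is a clique. In particular $|T|\leq3$. Consider the following union of faces of $P(\cB\cup\cC)$:
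$$
J_T=\bigcup_{B\in\sigma(T)}F_{T\cup\{B\}}.
$$
A point at infinity of one of these faces would lie on $\widetilde S'$ and in the interior of no member of $\cC$. There is no such point, so $J_T$ is compact. It is contractible, being star-shaped about any point of $F_{T\cup\sigma(T)}$.

Suppose that a point of $J_T$ lies exactly on the walls of $T\sqcup T'\sqcup T''$, with $T'\subset\cC$ and $\emptyset\neq T''\subset\cB$. Near that point $J_T$ is modelled on
$$
\R^j\times[0,\infty)^{T'}\times\partial\big([0,\infty)^{T''}\big).
$$
Thus $J_T$ is a manifold of dimension $3-|T|$, whose boundary is the union of the sets $J_{T\cup\{C'\}}$. According as $|T|$ is $1$, $2$ or $3$, it is a disc, an arc or a point. The link of a vertex $C$ of $L$ is therefore dual to a subdivision of the circle $\partial J_{\{C\}}$ into arcs, so it is a cycle.
\end{proof}

\begin{prop}\label{prop:pearls}
Let $S\subset\Omega(H)/H$ be a closed orientable smooth surface with no spherical component, and let $Z=S\times[-2,2]$ be a collar. There are an admissible family $\cC$, whose nerve $L$ is a surface, and an equivariant homeomorphism $\Phi$ of $\Omega(H)$ supported in $\widetilde Z$, such that:
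\begin{enumerate}
\item the union of the pearls of $\cC$ is $\Phi(\widetilde S\times[-1,1])$;
\item on each of the surfaces $\Phi(\widetilde S\times\{\pm1\})$, the pearls cut out a cell decomposition dual to $L$.
\end{enumerate}
\end{prop}

\begin{proof}
We may treat the components of $S$ separately, so assume that $S$ is connected and take $\cC$ as above. Let $\widetilde X$ be the union of its pearls. The quotient $X=\widetilde X/H$ is a compact connected three-manifold, with $S'$ in its interior.

By Lemma~\ref{lem:nerve}, the neighbors of a pearl $C$ cut out on $\partial C$ a closed chain of at least four round discs, in which only consecutive discs meet. The complement of their interiors consists of two polygons, each with one side on every circle of the chain. These polygons tile $\partial\widetilde X$. They make $\partial X$ a two-fold cover of the closed connected surface $L/H$, endowed with its dual cell decomposition.

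As $X$ contains $S'$, it separates $Z$, and so $\partial X$ is disconnected. Hence $\partial X$ has two components $\partial_\pm X$, each mapped homeomorphically onto $L/H$. The covering of the preimage of $\partial_\pm X$ by polygons and the covering of $\widetilde X$ by pearls have the same nerve, and all their nonempty intersections are contractible. So both inclusions $\partial_\pm X\subset X$ are homotopy equivalences.

The inclusions $S'\subset X\subset Z$ exhibit $\pi_1(S)$ as a retract of the closed surface group $\pi_1(X)$. Subgroups of infinite index in $\pi_1(X)$ are free, so this retract has finite index. The kernel of the retraction is then finite, hence trivial. Thus $\partial_+X$ and $\partial_-X$ are disjoint tame surfaces in $Z$ whose inclusions are homotopy equivalences. Closed incompressible surfaces in $S\times[-2,2]$ are parallel to the boundary \cite[\S3]{Waldhausen}. Therefore an isotopy of $Z$, fixed on $\partial Z$, takes $S\times[-1,1]$ to $X$. Lifting it gives $\Phi$.
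\end{proof}

\subsection{The reflection trick}

Keep the notation of Proposition~\ref{prop:pearls}. Let $R$ be the reflection group of $\cC$, and put $\Gamma=R\rtimes H$.

Let $Y$ be a contractible three-manifold on which $H$ acts freely, properly and cocompactly. Suppose that $\partial Y$ has an equivariant cell decomposition dual to $L$, with two-cells $Y_C$, $C\in\cC$. Define
$$
\cU(Y)=(R\times Y)/\sim,
$$
where $(r,y)\sim(r',y)$ if $r^{-1}r'$ belongs to the group generated by the reflections in the pearls $C$ with $y\in Y_C$.

\begin{thm}[Davis {\cite[\S8.1 and \S11.1]{Davis}}]\label{thm:davis}
The space $\cU(Y)$ is obtained from $Y$ by attaching the other copies of $Y$ one at a time, each along a disc in its boundary. It is a contractible three-manifold without boundary, on which $\Gamma$ acts properly and cocompactly.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:reflection}]
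Let $V$ and $S$ be as in Definition~\ref{dfn:border}. The group $H$ is infinite, because $\partial V$ has positive genus. Apply Proposition~\ref{prop:pearls}, and carry the cell decomposition of $\Phi(\widetilde S\times\{1\})$ over to $\partial\widetilde V$.

The group $\Gamma\cap G$ contains $H$, is torsion-free, and has finite index in $\Gamma$. Its elements have the form $rh$ with $h\in H$ and $r\in R$ of even length, so they preserve the orientation of $\cU(\widetilde V)$. Hence
$$
N=\cU(\widetilde V)/(\Gamma\cap G)
$$
is a closed orientable aspherical three-manifold. Its fundamental group contains no $\Z^2$, so $N$ is hyperbolic by the geometrization theorem. Finally, $\Omega(\Gamma\cap G)=\Omega(\Gamma)$ contains the complement of the pearls in $\Omega(H)$.
\end{proof}

For Theorem~\ref{thm:notembedded} we need to recognize the two sides of this hypersurface at infinity.

\begin{lem}\label{lem:sides}
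In the construction above, suppose that $\alpha,\beta\in\Omega(H)\setminus\widetilde Z$ are joined by an arc in $\Omega(H)$ that meets $\widetilde Z$ in a single segment $\{*\}\times[-2,2]$. Let $\Gamma'<\Gamma$ have finite index, and let $e\colon\cU(\widetilde V)\to\HH^4$ be a $\Gamma'$-equivariant embedding. Then the image of $e$ separates a neighborhood of $\alpha$ from a neighborhood of $\beta$.
\end{lem}

\begin{proof}
A $\Gamma'$-equivariant map $\cU(\widetilde V)\to\HH^4$ is proper, and its image accumulates only on $\Lambda(\Gamma)$. It therefore has a mod $2$ intersection number with every geodesic whose endpoints lie in $\Omega(\Gamma)$. This number does not change when the endpoints move along paths in $\Omega(\Gamma)$. It does not depend on the map either, since any two such maps are joined by a homotopy with tracks of bounded length. It suffices to show that it equals one for the endpoints $\alpha$ and $\beta$.

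Let $\widetilde S_0$ be the component of $\widetilde S$ crossed by the arc, and let $T$ be a clique of three pearls in $\Phi(\widetilde S_0\times[-1,1])$. The face $F_T$ of $P(\cC)$ is a complete geodesic, with one endpoint on each of the connected surfaces $\Phi(\widetilde S_0\times\{\pm1\})$. The image of the arc under $\Phi$ joins $\alpha$ to one of these surfaces and $\beta$ to the other, without entering the interior of a pearl. So we may compute with the geodesic $F_T$.

Triangulate $\widetilde V$ equivariantly, with the cells of its boundary as full subcomplexes. Send each vertex, equivariantly, to a point of $P(\cC)$ that lies on the wall of $C$ exactly when the vertex lies in the two-cell of $C$. Extend by normalized affine combinations in the hyperboloid model, and then by reflections. This gives a $\Gamma$-equivariant map $\Psi\colon\cU(\widetilde V)\to\HH^4$ for which $\Psi^{-1}(F_T)$ is a single point, the vertex dual to $T$.

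Near this point, $\cU(\widetilde V)$ is $\R^3$, and the three reflections of $T$ act by changing the signs of the coordinates. Composing $\Psi$ with the signed distances to the three walls gives an odd map to $\R^3$ with an isolated zero. By Borsuk's theorem its local degree is odd.
\end{proof}

\section{Two hypersurface groups with a common axis}
\label{sec:blocks}

We now prepare the pieces from which the dense subgroup is assembled.

\subsection{The groups and their tubes}

Fix a nontrivial element $a\in G$. Choose coordinates $(\xi_1,\xi_2,\xi_3)$ on $S^3\setminus\{\infty\}$ in which $a$ is an expanding homothety composed with a rotation about the $\xi_3$-axis. Then $\Omega(\langle a\rangle)=\R^3\setminus\{0\}$. In this domain consider the \emph{tubes}
$$
D_1=\{\xi_3\geq0\},\qquad D_2=\{\xi_3\leq0\}.
$$
Their \emph{core lines} $\ell_1$ and $\ell_2$ are the positive and the negative half of the $\xi_3$-axis. The interiors of $D_1$ and $D_2$ are the two open round balls of $S^3$ bounded by a common sphere. The tubes meet along the cylinder $\{\xi_3=0\}\setminus\{0\}$.

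Apply Proposition~\ref{prop:pearls} to the group $\langle a\rangle$ twice. For $i=1$ use the torus $\{\xi_3=-|\xi|/2\}/\langle a\rangle$, and for $i=2$ the torus $\{\xi_3=|\xi|/2\}/\langle a\rangle$. Take the collars disjoint from $\{|\xi_3|\leq|\xi|/4\}$. We obtain two groups
$$
A_i=R_i\rtimes\langle a\rangle<\Aut(\cT).
$$
The complement in $\R^3\setminus\{0\}$ of the interiors of the pearls of the $i$-th family has two components $Y_i^+$ and $Y_i^-$, each the product of a disc with $\R$. We label them so that $D_i\subset\Int Y_i^+$, and we put $\Omega_i^\pm=R_iY_i^\pm$.

\begin{lem}\label{lem:blocks}
For $i=1,2$ the following hold.
\begin{itemize}
\item[(a)] The sets $\Omega_i^+$ and $\Omega_i^-$ are disjoint, open and contractible, and $A_i$ acts properly and cocompactly on each. Their quotients by $A_i\cap G$ are closed three-manifolds that admit hyperbolic metrics.
\item[(b)] The tubes $gD_i$, for $g\in A_i/\langle a\rangle$, are pairwise disjoint and form a locally finite family in $\Omega_i^+$.
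\item[(c)] $\pi_1(\Omega_i^+\setminus\ell_i)\cong\Z$.
\end{itemize}
\end{lem}

\begin{proof}
The set $Y_i^+\sqcup Y_i^-$ is a strict fundamental domain for $R_i$ on an open set, so $\Omega_i^\pm\cong\cU(Y_i^\pm)$. Now (a) follows from Theorem~\ref{thm:davis} and geometrization. Each tube lies in the interior of its own copy of $Y_i^+$, which gives (b). By Theorem~\ref{thm:davis} again, $\Omega_i^+\setminus\ell_i$ is built from $Y_i^+\setminus\ell_i\simeq S^1$ by attaching contractible pieces along discs. This gives (c).
\end{proof}

\subsection{Fibers}

By Stallings's theorem \cite{Stallings}, an epimorphism to $\Z$ with finitely generated kernel, defined on the fundamental group of a closed hyperbolic three-manifold, is induced by a fibration over the circle. We need fibrations whose rates along two core lines are in prescribed $2$-adic relation, and whose fibers cross these lines only once. Let $\nu$ denote the $2$-adic valuation.

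\begin{lem}\label{lem:fibers}
Let $(A,\Omega^+,\ell)$ be one of the triples $(A_i,\Omega_i^+,\ell_i)$, and let $k_0\geq1$ be an integer. There are a normal subgroup $A'$ of finite index in $A$ with $A'<G$, an element $x\in A\cap G$, and epimorphisms $\varphi,\psi\colon A'\to\Z$ whose kernels are closed surface groups, with the following properties. Write $\langle a\rangle\cap A'=\langle c\rangle$, where $c=a^k$ and $k>0$.
\begin{itemize}
\item[(a)] The integer $k$ is a multiple of $k_0$.
\item[(b)] Both $\varphi$ and $\psi$ are positive on $c$ and on $xcx^{-1}$, and
$$
\nu(\varphi(c))>\nu(\varphi(xcx^{-1})),\qquad
\nu(\psi(c))<\nu(\psi(xcx^{-1})).
$$
\item[(c)] For $\theta\in\{\varphi,\psi\}$ there is a properly embedded smooth plane in $\Omega^+$, invariant and cocompact under $\ker\theta$, that meets each of the lines $g\ell$ and $gx\ell$, $g\in A'$, transversally in exactly one point.
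\end{itemize}
\end{lem}

We defer the proof to Subsection~\ref{subsec:fibers}. By (b), the elements $c$ and $xcx^{-1}$ are not conjugate in $A'$. Hence $\ell$ and $x\ell$ lie in different $A'$-orbits.

\section{A dense bordered subgroup}
\label{sec:dense}

The subgroup $H$ of Theorem~\ref{thm:dense} is defined and shown to be dense in Subsection~\ref{subsec:closure}. We show that it is bordered in Subsection~\ref{subsec:border}, and draw the consequences in Subsection~\ref{subsec:main}.

\subsection{The subgroup and its profinite closure}
\label{subsec:closure}

Apply Lemma~\ref{lem:fibers} first to $A_2$, obtaining $A_2'$, $y$, $\varphi_2$ and $\psi_2$. Then apply it to $A_1$, obtaining $A_1'$, $x$, $\varphi_1$ and $c$. By part (a) we can arrange that $c\in A_2'$. The positive integers
$$
p=\varphi_1(c),\quad p'=\varphi_1(xcx^{-1}),\quad
q=\psi_2(c),\quad q'=\psi_2(ycy^{-1})
$$
satisfy
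\begin{equation}\label{eqn:valuations}
\nu(p)>\nu(p'),\qquad \nu(q)<\nu(q').
\end{equation}
In particular $p$ is even. Choose $z\in A_1'$ with $\varphi_1(z)=p/2$, and put
$$
\Sigma_u=\ker\varphi_1,\qquad\Sigma_v=\ker\psi_2,\qquad
\Sigma_w=\ker\varphi_2,\qquad t=xy^{-1}.
$$
By part (b), $\varphi_2$ and $\psi_2$ are not proportional. So there is $s\in\Sigma_w$ with $\psi_2(s)\neq0$.

Fix a closed round ball $E\subset\{0<\xi_3<|\xi|/4\}$ whose $\langle a\rangle$-translates are pairwise disjoint. As $E\subset\Int Y_2^+\setminus D_2$, all its $A_2$-translates are pairwise disjoint, and they miss the tubes of $A_2$.

\begin{lem}\label{lem:generators}
The group $G$ has generators $g_1,\dots,g_n$ such that, for each $i$, there are disjoint closed round balls $E_i^-,E_i^+\subset\Int E$ with $g_i(S^3\setminus\Int E_i^-)=E_i^+$.
\end{lem}

\begin{proof}
Choose $b\in G$ whose attracting and repelling fixed points $b^\pm$ lie in $\Int E$. Take disjoint closed round balls $E^\pm\subset\Int E$ centered at them. No $\gamma\in G$ sends $b^+$ to $b^-$: by discreteness it would reverse the axis of $b$, and so have a fixed point in $\HH^4$.

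Let $\gamma$ range over a finite generating set of $G$. For large $j$, the elements $b^j$ and $b^j\gamma b^j$ all map $S^3\setminus\Int E^-$ into $E^+$, and they generate $G$. Call them $g_i$. Let $E_i^-=E^-$, and let $E_i^+$ be the image of $S^3\setminus\Int E^-$ under $g_i$.
\end{proof}

Set $h_i=s^ig_is^{-i}$, and define
$$
H=\big\langle\,\Sigma_u,\ \Sigma_v,\ z\Sigma_wz^{-1},\ t,\ h_1,\dots,h_n\,\big\rangle<G.
$$

\begin{prop}\label{prop:dense}
The subgroup $H$ is dense in $G$.
\end{prop}

\begin{proof}
Let $G'<G$ be a subgroup of finite index that contains $H$. Since it contains $\Sigma_u$ and $\Sigma_v$, there are integers $d,d'\geq1$ with
$$
G'\cap A_1'=\varphi_1^{-1}(d\Z),\qquad G'\cap A_2'=\psi_2^{-1}(d'\Z).
$$
Let $m$ and $m'$ be the least positive integers such that $c^m$ and $xc^{m'}x^{-1}$ belong to $G'$. As $t\in G'$, the number $m'$ is also the least positive integer with $yc^{m'}y^{-1}\in G'$. Computing in $A_1'$ and in $A_2'$ gives
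\begin{align*}
\nu(m)&=\max\{\nu(d)-\nu(p),0\}=\max\{\nu(d')-\nu(q),0\},\\
\nu(m')&=\max\{\nu(d)-\nu(p'),0\}=\max\{\nu(d')-\nu(q'),0\}.
\end{align*}
By \eqref{eqn:valuations}, the right-hand expressions show that $\nu(m)\geq\nu(m')$. If we had $\nu(d)\geq\nu(p)$, the middle ones would give $\nu(m)<\nu(m')$. Hence $\nu(d)<\nu(p)$.

It follows that $\gcd(d,p)$ divides $p/2$, so $jp\equiv p/2 \pmod d$ for some $j$. Then $c^jz^{-1}\in G'$. Since $c\in A_2'$ normalizes $\Sigma_w$,
$$
G'\supset(c^jz^{-1})\,z\Sigma_wz^{-1}\,(c^jz^{-1})^{-1}=\Sigma_w.
$$
So $G'$ contains $s$, and therefore every $g_i=s^{-i}h_is^i$. Thus $G'=G$.
\end{proof}

\subsection{Construction of the border}
\label{subsec:border}

We describe part of $\Omega(H)$ by Klein combination along round spheres. To each index $j\in\{u,v,w\}$ we attach two domains $\Omega_j^\pm$, on which $\Sigma_j$ acts, and some closed subsets of $\Omega_j^+$, called \emph{holes}:
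$$
\begin{array}{c|c|l}
j&\Omega_j^\pm&\text{holes}\\ \hline
u&\Omega_1^\pm&D_1,\ \ xD_1,\ \ zD_1\\
v&\Omega_2^\pm&D_2,\ \ yD_2,\ \ s^iE_i^-,\ \ s^iE_i^+\quad(1\leq i\leq n)\\
w&\Omega_2^\pm&D_2
\end{array}
$$

For each $j$, the union of the holes projects injectively to $\Omega_j^+/\Sigma_j$. Indeed, by Lemma~\ref{lem:fibers}(b) the tubes have trivial stabilizers in $\Sigma_j$. The tube $xD_1$ is not in the $A_1'$-orbit of $D_1$, and $yD_2$ is not in the $A_2'$-orbit of $D_2$. The tubes $D_1$ and $zD_1$ are not $\Sigma_u$-equivalent, because $\varphi_1(z)\notin p\Z$. Finally, $E,sE,\dots,s^nE$ lie in distinct $\Sigma_v$-orbits, because $\psi_2(s)\neq0$.

Pair the holes by the following elements of $G$:
$$
\begin{array}{c|c|c}
\text{element}&\text{first hole}&\text{second hole}\\ \hline
1&D_2\text{ at }v&D_1\text{ at }u\\
t&yD_2\text{ at }v&xD_1\text{ at }u\\
z&D_2\text{ at }w&zD_1\text{ at }u\\
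h_i&s^iE_i^-\text{ at }v&s^iE_i^+\text{ at }v
\end{array}
$$
The interior of every hole is an open round ball of $S^3$. Each element in the table takes the exterior of the first ball to the interior of the second. It also identifies the boundaries of the two holes in their respective domains. We call these boundaries \emph{seams}; they are cylinders or spheres.

The pairings are the edges of a connected graph of groups, with vertex groups $\Sigma_u,\Sigma_v,\Sigma_w$ and trivial edge groups. Its fundamental group
$$
\widehat H=\Sigma_u*\Sigma_v*\Sigma_w*F_{n+1}
$$
maps onto $H$: the factor $\Sigma_w$ goes to $z\Sigma_wz^{-1}$, and the free generators go to $t,h_1,\dots,h_n$.

Let $O_j$ be $\Omega_j^+$ with the interiors of all $\Sigma_j$-translates of its holes removed. Let $Q$ be the manifold obtained by gluing the quotients $O_j/\Sigma_j$ along the paired seams.

\begin{lem}\label{lem:combination}
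The map $\widehat H\to H$ is an isomorphism. The disjoint union of $Q$ and the three manifolds $\Omega_j^-/\Sigma_j$ embeds naturally as an open subset of $\Omega(H)/H$.
\end{lem}

\begin{proof}
Glue copies of the sets $O_j\sqcup\Omega_j^-$ along their seams, following the Bass--Serre tree. The result is a manifold $\widehat O$ on which $\widehat H$ acts freely and properly, and the quotient is the disjoint union in the statement. The pairing elements define an equivariant local homeomorphism $\widehat O\to S^3$, which is injective on each piece.

Consider the image of a piece, and an edge of the tree issuing from it. The adjacent piece, apart from the common seam, lies in the interior of the corresponding hole. So do the interiors of all the other holes of that adjacent piece. By induction, everything beyond the edge is mapped into the interior of this hole, except for the seam itself. Hence $\widehat O\to S^3$ is injective.

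It follows that $\widehat H\to H$ is injective. The image of $\widehat O$ is an invariant open set on which $H$ acts properly, so it is contained in $\Omega(H)$.
\end{proof}

The ball $E$ is contained in $O_v$, and it embeds in $Q$. Let $\alpha,\beta\in\Int E$ be the two fixed points of $g_1$.

\begin{prop}\label{prop:border}
The subgroup $H$ is bordered. The surface $S$ can be chosen so that $\widetilde S\cap E$ is a single disc, separating $\alpha$ from $\beta$ in $E$.
\end{prop}

\begin{proof}
The planes of Lemma~\ref{lem:fibers}(c) give closed surfaces $S_j\subset\Omega_j^+/\Sigma_j$ whose inclusions are homotopy equivalences. The manifold $\Omega_j^+/\Sigma_j$ is the product of a fiber with $\R$, and $S_j$ separates its two ends. Co-orient $S_j$ towards the end where the epimorphism defining $\Sigma_j$ tends to $+\infty$.

The surface $S_j$ crosses the core line of each tubular hole once, so it meets a thin tube around that line in one meridian disc. Expand the thin tubes by isotopies supported in disjoint neighborhoods of the holes. After this, $S_j$ meets each tubular hole in one meridian disc.

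A tubular hole $gD_i$ is preserved by $gag^{-1}$. By the positivity in Lemma~\ref{lem:fibers}(b), its meridian disc is co-oriented towards the attracting fixed point of $gag^{-1}$. The pairing elements $1$, $t$ and $z$ match these attracting fixed points. Essential simple closed curves in a cylinder are isotopic. So, after an isotopy near the seams, the boundaries of the meridian discs are matched by the pairings, together with their co-orientations.

The complement of the tubular holes in $\Omega_v^+/\Sigma_v$ is connected. A compactly supported isotopy of this complement can carry small balls centered on $S_v$ onto the balls $E$ and $s^iE_i^\pm$, in any prescribed orientation preserving manner. We use it to make $S_v$ meet each of these balls transversally in one disc. We require that the disc in $E$ separate $\alpha$ from $\beta$, and that $h_i$ match the co-oriented boundaries of the discs in $s^iE_i^-$ and $s^iE_i^+$.

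Remove from the surfaces $S_j$ their discs in the holes. The remaining pieces fit together to form a closed connected co-oriented surface $S^+\subset Q$, which we smooth along the seams. It is orientable, since $Q$ is, and it has positive genus.

By Lemma~\ref{lem:blocks}(a) and Stallings's theorem, $\Omega_j^-/\Sigma_j$ is also the product of a closed orientable surface with $\R$. Let $S_j^-$ be a level surface in it, and set
$$
S=S^+\sqcup S_u^-\sqcup S_v^-\sqcup S_w^-\subset\Omega(H)/H.
$$

To build $V$, take the three products $S_j\times[0,1]$. In the surfaces $S_j\times\{1\}$, identify in pairs the discs that were removed, by homeomorphisms extending the identifications of their boundaries. The result is a compact three-manifold with $\pi_1(V)=\widehat H=H$. Its universal cover is a tree of copies of $\R^2\times[0,1]$ glued along discs, so it is contractible.

The boundary of $V$ consists of $S^+$ and the three surfaces $S_j\times\{0\}$. The preimages of $S^+$ in $\widetilde V$ and in $\widehat O$ are made of the same punctured planes, glued along the same tree. The universal covers of $S_j\times\{0\}$ and $S_j^-$ are $\Sigma_j$-equivariantly homeomorphic, as both are closed surfaces with fundamental group $\Sigma_j$. Thus $\partial\widetilde V$ and $\widetilde S$ are $H$-equivariantly homeomorphic. Lastly, $V$ is orientable, because $S^+$ is orientable and $\pi_1(S^+)\to\pi_1(V)$ is onto.
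\end{proof}

Propositions~\ref{prop:dense} and~\ref{prop:border} prove Theorem~\ref{thm:dense}.

\subsection{The hypersurface}
\label{subsec:main}

Take $H$ and $S$ as above. Join $\alpha$ to $\beta$ by an arc in $E$ that crosses $\widetilde S$ once and transversally. Choose a thin collar $Z$ of $S$ whose preimage meets this arc in a single vertical segment and misses its endpoints. Let $\Gamma$ and $N$ be given by the proof of Theorem~\ref{thm:reflection} for this collar. As $M$ is aspherical, the inclusion $\pi_1(N)=\Gamma\cap G<G$ is induced by a map $f\colon N\to M$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $f$ lifts to a finite cover of $M$, then a subgroup of $G$ corresponding to that cover contains $\Gamma\cap G$, and hence $H$. By Proposition~\ref{prop:dense} the cover has degree one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:notembedded}]
Suppose that $f$ is virtually embedded. Then there are subgroups of finite index $\Gamma'<\Gamma\cap G$ and $G'<G$, with $\Gamma'<G'$, and a $\Gamma'$-equivariant embedding $\cU(\widetilde V)\to\HH^4$ whose image $W$ is equal to or disjoint from each of its $G'$-translates. By Lemma~\ref{lem:sides}, $W$ separates a neighborhood of $\alpha$ from a neighborhood of $\beta$.

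Since $H$ is dense, $G=G'H$. Write $s^{-1}=g'h$ with $g'\in G'$ and $h\in H$. The connected set $g'W$ accumulates at every point of
$$
g'\Lambda(\Gamma)=s^{-1}\Lambda(\Gamma).
$$
This set contains $\alpha$ and $\beta$, the fixed points of $g_1=s^{-1}h_1s$. So $g'W$ has points on both sides of $W$. It is then neither equal to $W$ nor disjoint from it, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
The group $\pi_1(N)$ is finitely presented and dense. It has infinite index, because its domain of discontinuity is nonempty.

By \cite{AgolHaken}, some finite cover $N'$ of $N$ fibers over the circle. Let $\Sigma$ be the fundamental group of the fiber. The profinite closure of $\pi_1(N')$ in $G$ has finite index, since $\pi_1(N)$ is dense. If $\Sigma$ were closed in $G$, its normalizer would be closed too, and would therefore have finite index. Then $\Lambda(\Sigma)$ would be all of $S^3$, whereas $\Omega(\Gamma)\neq\emptyset$.
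\end{proof}

\subsection{Fibers that cross the core lines once}
\label{subsec:fibers}

It remains to prove Lemma~\ref{lem:fibers}. We use three known properties of the fundamental group $\pi$ of a closed orientable hyperbolic three-manifold. A rational cohomology class is called \emph{fibered} if a positive multiple of it is induced by a fibration over the circle.
\begin{itemize}
\item[(F1)] Every quasiconvex subgroup of $\pi$ is a retract of a subgroup of finite index \cite{AgolHaken,HaglundWise}.
\item[(F2)] The fibered classes form an open subset of $H^1(\pi;\Q)$ \cite{Thurston}. Every nonzero class becomes a limit of fibered classes on some subgroup of finite index \cite{AgolCriteria,AgolHaken}, and then on every further subgroup of finite index.
\item[(F3)] Double cosets of cyclic subgroups are closed in the profinite topology of $\pi$ \cite{HWZ}.
\end{itemize}

\begin{proof}[Proof of Lemma~\ref{lem:fibers}]
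\emph{Choice of the classes.} By Lemma~\ref{lem:blocks}, $A\cap G$ is a closed hyperbolic three-manifold group. Choose $x_0\in A\cap G$ so that $a$ and $x_0ax_0^{-1}$ have no nontrivial common power. High powers of these two elements freely generate a quasiconvex subgroup. By (F1), they are rationally independent in the homology of a subgroup of finite index. In particular some class of that subgroup is positive on both.

Apply (F2) to this class and pass to a normal core. We get a normal subgroup $A_0$ of finite index in $A$, contained in $G$, with the following property. If $c_0$ is the positive power of $a$ that generates $\langle a\rangle\cap A_0$, then the map
$$
H^1(A_0;\Q)\to\Q^2,\qquad
\theta\mapsto\big(\theta(c_0),\theta(x_0c_0x_0^{-1})\big),
$$
is onto, and sends some fibered class into the open positive quadrant. The images of the fibered classes thus fill a nonempty open subset of that quadrant. Every interval contains rational numbers of positive and of negative $2$-adic valuation. Hence there are fibered epimorphisms $\varphi,\psi\colon A_0\to\Z$ that satisfy (b), with $c_0$ and $x_0$ in place of $c$ and $x$.

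These conditions persist when we replace $c_0$ by a positive power, $x_0$ by any element of $A_0x_0$, or the classes by positive multiples.

\medskip
\emph{One plane and one line.} Fix an $A$-invariant Riemannian metric on $\Omega^+$. Let $\mathcal L$ be the set of lines $g\ell$ and $gx_0\ell$, for $g\in A_0$. They cover two closed curves in $\Omega^+/A_0$. For $\theta\in\{\varphi,\psi\}$, choose a fiber of $\theta$ transverse to these curves. Its preimage is a union of planes $\Pi_j$, $j\in\Z$, and $g\in A_0$ shifts the index by $\theta(g)$.

The stabilizer of a line $\lambda\in\mathcal L$ shifts the index nontrivially. Hence the pairs $(\lambda,\Pi_j)$ fall into finitely many $A_0$-orbits, and each set $\lambda\cap\Pi_j$ is finite. It has odd cardinality, as the ends of $\lambda$ lie on opposite sides of $\Pi_j$.

Suppose that a properly embedded plane $\Pi$ meets $\lambda$ transversally in finitely many points, and in more than one. Then $\pi_1(\Pi\setminus\lambda)$ is nonabelian, while $\pi_1(\Omega^+\setminus\lambda)\cong\Z$ by Lemma~\ref{lem:blocks}(c). The loop theorem gives a compressing disc for $\Pi\setminus\lambda$ in $\Omega^+\setminus\lambda$. Its boundary encloses a disc in $\Pi$ that meets $\lambda$. Replacing the latter disc by the former gives an embedded plane with fewer intersection points, whose number has the same parity.

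By iteration, each $\Pi_j$ can be turned into an embedded plane that meets $\lambda$ exactly once, by exchanging a disc $\Delta\subset\Pi_j$ for a disc $\Delta'$ with the same boundary. There are finitely many orbits of pairs, so we can fix $r>0$ such that $\Delta\cup\Delta'$ always lies within distance $r$ of $\lambda$, for both classes.

\medskip
\emph{Moving the lines apart.} The group $A_0$ acts properly on $\Omega^+$, and the cyclic stabilizer of each line acts cocompactly on that line. So for $\lambda,\lambda'\in\mathcal L$ the set
$$
\mathcal D(\lambda,\lambda')=\{g\in A_0\mid g\lambda\neq\lambda',\ \operatorname{dist}(g\lambda,\lambda')\leq2r\}
$$
is a finite union of double cosets of cyclic subgroups. It is not all of $A_0$: this group is isomorphic to a Zariski dense subgroup of $PSL_2(\mathbf C)$, where each such double coset lies in a subvariety of dimension at most two.

The lines $\ell$ and $x_0\ell$ are in different $A_0$-orbits, since $\varphi$ takes different values on $c_0$ and $x_0c_0x_0^{-1}$. We can therefore choose $x\in A_0x_0$ with $\operatorname{dist}(x\ell,\ell)>2r$. Then none of the sets $\mathcal D(\lambda,\lambda')$ with $\lambda,\lambda'\in\{\ell,x\ell\}$ contains the identity. By (F3), some subgroup $A'$ of finite index in $A_0$ misses all of them.

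We may take $A'$ normal in $A$, and contained in the kernel of
$$
A=R\rtimes\langle a\rangle\to\langle a\rangle/\langle a^{k_0}\rangle.
$$
This gives (a). Restricting $\varphi$ and $\psi$ to $A'$ and rescaling them to be epimorphisms gives (b).

Distinct lines among the $g\ell$ and $gx\ell$, $g\in A'$, are now more than $2r$ apart. For $\theta\in\{\varphi,\psi\}$, the kernel of $\theta$ in $A'$ acts cocompactly on $\Pi_0$, and freely on this set of lines. Choose a disc exchange for one line in each orbit, and spread these choices equivariantly. The exchanges take place in pairwise disjoint neighborhoods of the lines, which form a locally finite family. They can thus be performed simultaneously. After smoothing, the resulting plane satisfies (c).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AgolCriteria}
Ian Agol.
\newblock Criteria for virtual fibering.
\newblock {\em J. Topol.}, 1:269--284, 2008.

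\bibitem{AgolHaken}
Ian Agol.
\newblock The virtual Haken conjecture.
\newblock {\em Doc. Math.}, 18:1045--1087, 2013.
\newblock With an appendix by Agol, Daniel Groves and Jason Manning.

\bibitem{ALR}
Ian Agol, Darren~D. Long, and Alan~W. Reid.
\newblock The Bianchi groups are separable on geometrically finite subgroups.
\newblock {\em Ann. of Math. (2)}, 153:599--621, 2001.

\bibitem{ApanasovTetenov}
Boris~N. Apanasov and Andrei~V. Tetenov.
\newblock Nontrivial cobordisms with geometrically finite hyperbolic structures.
\newblock {\em J. Differential Geom.}, 28:407--422, 1988.

\bibitem{BHW}
Nicolas Bergeron, Fr\'ed\'eric Haglund, and Daniel~T. Wise.
\newblock Hyperplane sections in arithmetic hyperbolic manifolds.
\newblock {\em J. Lond. Math. Soc. (2)}, 83:431--448, 2011.

\bibitem{BowditchMess}
Brian~H. Bowditch and Geoffrey Mess.
\newblock A 4-dimensional Kleinian group.
\newblock {\em Trans. Amer. Math. Soc.}, 344:391--405, 1994.

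\bibitem{Davis}
Michael~W. Davis.
\newblock {\em The geometry and topology of Coxeter groups}.
\newblock Princeton University Press, Princeton, NJ, 2008.

\bibitem{GLT}
Mikhail Gromov, H.~Blaine Lawson, Jr., and William~P. Thurston.
\newblock Hyperbolic 4-manifolds and conformally flat 3-manifolds.
\newblock {\em Inst. Hautes \'Etudes Sci. Publ. Math.}, 68:27--45, 1988.

\bibitem{HaglundWise}
Fr\'ed\'eric Haglund and Daniel~T. Wise.
\newblock Special cube complexes.
\newblock {\em Geom. Funct. Anal.}, 17:1551--1620, 2008.

\bibitem{HWZ}
Emily Hamilton, Henry Wilton, and Pavel~A. Zalesskii.
\newblock Separability of double cosets and conjugacy classes in 3-manifold groups.
\newblock {\em J. Lond. Math. Soc. (2)}, 87:269--288, 2013.

\bibitem{HanJiang}
Xiaolong~Hans Han and Ruojing Jiang.
\newblock Asymptotically geodesic hypersurfaces and the fundamental groups of hyperbolic manifolds.
\newblock {\em Preprint, arXiv:2603.24869}, 2026.

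\bibitem{Hirsch}
Morris~W. Hirsch.
\newblock Immersions of manifolds.
\newblock {\em Trans. Amer. Math. Soc.}, 93:242--276, 1959.

\bibitem{KP}
Michael Kapovich and Leonid Potyagailo.
\newblock On the absence of Ahlfors' finiteness theorem for Kleinian groups in dimension three.
\newblock {\em Topology Appl.}, 40:83--91, 1991.

\bibitem{LongImmersions}
Darren~D. Long.
\newblock Immersions and embeddings of totally geodesic surfaces.
\newblock {\em Bull. London Math. Soc.}, 19:481--484, 1987.

\bibitem{LongEngulfing}
Darren~D. Long.
\newblock Engulfing and subgroup separability for hyperbolic groups.
\newblock {\em Trans. Amer. Math. Soc.}, 308:849--859, 1988.

\bibitem{Matsumoto}
Saburo Matsumoto.
\newblock Lifting $\pi_1$-injective surfaces immersed in 3-manifolds: a brief survey.
\newblock {\em RIMS K\^oky\^uroku}, 1272, 2002.

\bibitem{RubinsteinWang}
J.~Hyam Rubinstein and Shicheng Wang.
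\newblock $\pi_1$-injective surfaces in graph manifolds.
\newblock {\em Comment. Math. Helv.}, 73:499--515, 1998.

\bibitem{Scott}
Peter Scott.
\newblock Subgroups of surface groups are almost geometric.
\newblock {\em J. London Math. Soc. (2)}, 17:555--565, 1978.

\bibitem{Stallings}
John Stallings.
\newblock On fibering certain 3-manifolds.
\newblock In {\em Topology of 3-manifolds and related topics}, pages 95--100. Prentice-Hall, 1962.

\bibitem{Sullivan}
Dennis Sullivan.
\newblock Hyperbolic geometry and homeomorphisms.
\newblock In {\em Geometric topology (Athens, Ga., 1977)}, pages 543--555. Academic Press, 1979.

\bibitem{SunDuke}
Hongbin Sun.
\newblock Non-LERFness of arithmetic hyperbolic manifold groups and mixed 3-manifold groups.
\newblock {\em Duke Math. J.}, 168:655--696, 2019. arXiv:1608.04816.

\bibitem{SunAmalgams}
Hongbin Sun.
\newblock Geometrically finite amalgamations of hyperbolic 3-manifold groups are not LERF.
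\newblock {\em Proc. Lond. Math. Soc. (3)}, 118:257--283, 2019.

\bibitem{Thurston}
William~P. Thurston.
\newblock A norm for the homology of 3-manifolds.
\newblock {\em Mem. Amer. Math. Soc.}, 59(339):99--130, 1986.

\bibitem{Waldhausen}
Friedhelm Waldhausen.
\newblock On irreducible 3-manifolds which are sufficiently large.
\newblock {\em Ann. of Math. (2)}, 87:56--88, 1968.

\end{thebibliography}

\end{document}
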